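\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ad}{\mathbb A}
\newcommand{\hh}{\mathbf h}
\newcommand{\nn}{\mathbf n}
\newcommand{\mm}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title[Rational points on Fano threefolds]{Rational points on conic bundles and Fano threefolds of large Picard number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
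We prove Manin's conjecture, with Peyre's constant and equidistribution, for Fano threefolds over $\QQ$ with enough conic bundles. The method counts points of given multi-height along a tower of projective lines and uses no group action. As an application, we settle the conjecture for every split smooth Fano threefold of Picard number $4$, $5$, $6$ or $7$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth Fano threefold over $\QQ$ with Picard number $\rho$. We assume that $X$ is \emph{split}, meaning that it has a rational point and that Galois acts trivially on its geometric Picard group. Let $H$ be the height attached to an adelic metric on $-K_X$. Manin's conjecture \cite{FMT}, as refined in \cite{Pey95}, \cite{Pey03}, \cite{LST}, predicts that
\[
\#\{x\in X(\QQ)-Z: H(x)\le B\}\sim cB(\log B)^{\rho-1}
\]
for a suitable thin set $Z$ and an explicit constant $c>0$.

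Lower bounds for Fano threefolds were studied in \cite{Man} and upper bounds in \cite{Tan20}. Most known asymptotic formulas require a large automorphism group. This is so for toric varieties \cite{BT}, for compactifications of vector groups \cite{CLT}, \cite{HM}, and for the spherical threefolds of \cite{BBDG}. No such group is available in general, even when $\rho$ is large.

A second approach is to count along the fibers of a conic bundle. This only reaches points whose height is large compared with that of their image, so one needs several fibrations with complementary ranges. This idea was used for a quartic del Pezzo surface in \cite{dlBB}, for a quadric bundle in \cite{BHB}, and for quintic del Pezzo surfaces in \cite{HBL}. These are the closest predecessors of the present paper. For a threefold, the sum over the base becomes a divisor problem on a surface, in regions of all shapes. One must also control those fibers whose lattice of solutions has a very short vector.

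We address both problems by fixing the heights for all line bundles at once, as proposed in \cite{Pey21}. For each multi-height we choose a conic bundle, a component of each degenerate fiber, and a ruling of the base. The count then consists of three successive lattice problems of rank two, each with a sharp upper bound. A short vector in a fiber is itself a rational point of $X$ of small height, so the upper bounds from the other conic bundles show that short vectors are rare.

\begin{definition}\label{def:adm}
An \emph{admissible conic bundle} is a morphism $\pi\colon X\to \PP(\mathcal V)\to Y$ over $\QQ$ of the following kind. The bundle $\mathcal V$ has rank two. The first map blows up $k\ge1$ smooth geometrically irreducible curves which map isomorphically onto disjoint curves $\Delta_1,\ldots,\Delta_k\subset Y$. With $\Delta=\sum\Delta_j$, we require that either
\begin{enumerate}
\item[(a)] $Y=\PP^1\times\PP^1$ and $\Delta$ has bidegree $(d_1,d_2)$ with $d_1+d_2\le4$, or
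\item[(b)] $Y=\FF_1$ is the blowup of $\PP^2$ at a point, with exceptional curve $\sigma$, the curve $\Delta_1$ is a line or a conic missing that point, and $\Delta=\Delta_1$ or $\Delta=\Delta_1+\sigma$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:conic}
Let $X$ be a split smooth Fano threefold over $\QQ$. Assume it has admissible conic bundles $\pi_1,\ldots,\pi_r$, with $r\ge1$ and bases $Y_1,\ldots,Y_r$, such that the class $-\sum_i K_{X/Y_i}$ is effective or zero. Then there is a thin set $Z_0\subset X(\QQ)$ such that for every thin set $Z\supset Z_0$, every adelic metric on $-K_X$ and every continuous function $f$ on $X(\Ad)$,
\begin{equation}\label{eq:main}
\sum_{\substack{x\in X(\QQ)-Z\\ H(x)\le B}}f(x)
=\alpha(X)\left(\int_{X(\Ad)}f\,d\tau_X+o(1)\right)B(\log B)^{\rho-1}.
\end{equation}
\end{theorem}

The objects in this formula are the following:
\begin{itemize}
\item[--] $\alpha(X)$ is the volume of the slice $\pair{\beta}{-K_X}=1$ of the cone $\Lambda$ dual to the effective cone (\S\ref{sec:heights}),
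\item[--] $\tau_X$ is the Tamagawa measure (\S\ref{sec:heights}), so $\alpha(X)\tau_X(X(\Ad))$ is Peyre's constant for the rational variety $X$,
\item[--] and $Z_0$ consists of a proper closed subset and of the points above which a certain quadratic or cubic form becomes reducible (\S\ref{sec:upper}).
\end{itemize}

\subsection{Fano threefolds of large Picard number}

The hypothesis of Theorem~\ref{thm:conic} can be checked against the classification of Mori and Mukai \cite{MM}.

\begin{theorem}\label{thm:fano}
The conclusion of Theorem~\ref{thm:conic} holds for every split smooth Fano threefold over $\QQ$ with $4\le\rho\le7$.
\end{theorem}

There are eighteen such families. Six are toric, and for these the result is known \cite{BT}, \cite{Hua}. The other twelve are treated by one argument. A few of them are accessible by the methods mentioned above or by \cite{dlB}. Others have moduli and only finitely many automorphisms, such as the general blowup of $(\PP^1)^3$ along a curve of tridegree $(1,1,3)$.

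Our result stops at $\rho=7$. A Fano threefold with $\rho\ge8$ is the product of a line and a del Pezzo surface of degree at most three, and Manin's conjecture is open for those surfaces (see \cite{Tan26} for a recent account). We do not treat non-split forms, and we obtain no rate of convergence in \eqref{eq:main}.

\subsubsection{The thin set}

The blowup along a curve $C$ of tridegree $(1,1,3)$ shows why $Z_0$ is allowed to be Zariski dense. The general fiber of its third projection is a quintic del Pezzo surface. Over the image of a rational point of $C$, such a fiber has Picard number at least $4=\rho$. Each of these fibers should therefore contribute at least the order of the main term, as in \cite{BTcubic}. All of them lie in $Z_0$.

\subsubsection*{Notation}

Finite sets $S$ of places contain $\infty$, and $\QQ_S=\prod_{v\in S}\QQ_v$. Projective bundles parametrize lines. We set $\psi(n)=\#\PP^1(\ZZ/n)$ and let $\omega(n)$ be the number of prime factors of $n$. Pullbacks of divisor classes are left out of the notation. Implied constants may depend on $X$, on the metrics, and on an arbitrarily small $\eps>0$.

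\section{Rational points on projective lines}

\subsection{Preliminaries on heights}\label{sec:heights}

Let $V$ be $X$ or one of the smooth varieties to which we map it. Let $N_V=\Hom(\Pic V,\RR)$, with the Haar measure $du$ for which $\Hom(\Pic V,\ZZ)$ is unimodular. Adelic metrics on a basis of $\Pic V$ give a logarithmic \emph{multi-height} $\hh\colon V(\QQ)\to N_V$. The induced metric on $-K_V$ gives local measures $\tau_{V,v}$ and the Tamagawa measure \cite{Pey95}
\[
\tau_V=\tau_{V,\infty}\prod_p(1-p^{-1})^{\operatorname{rk}\Pic V}\tau_{V,p}.
\]
The factor at $p$ has total mass $1+O(p^{-3/2})$. On $V(\Ad)\times N_V$ we set
\[
d\mm_V=d\tau_V\cdot e^{\pair{u}{-K_V}}\,du.
\]

A change of metrics replaces $\hh(x)$ by $\hh(x)+\phi(x)$ for a continuous map $\phi\colon V(\Ad)\to N_V$. The map $(x,u)\mapsto(x,u+\phi(x))$ takes the old measure $\mm_V$ to the new one. Equidistribution with respect to $\mm_V$ is therefore independent of the metrics, and we may choose them as we please.

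The effective cone of a Fano variety is rational polyhedral \cite{BCHM}. Let $\Lambda\subset N_X$ be its dual. The slices $\pair{\beta}{-K_X}=L$ carry the quotient of $d\beta$ by $dL$, and this defines $\alpha(X)$.

\subsection{Lattices of rank two}

Let $W$ be a Euclidean lattice of rank two. If $x\in\PP(W)(\QQ)$ has primitive generator $w$, its anticanonical height is
\[
h(x)=\log\big(|w|^2/\operatorname{covol}W\big).
\]
Let $d_\infty(x,x')$ be the sine of the angle between two lines and let $d_p(x,x')=|w\wedge w'|_p$. An \emph{adelic ball of radius $r$} is a product of balls for these distances whose radii $r_v\le1$ are almost all equal to $1$ and have product $r$. The next bound is standard, cf.~\cite{HB}.

\begin{lemma}\label{lem:gap}
An adelic ball of radius $r$ contains $O(1+re^a)$ rational points with $h\le a$. The implied constant is absolute.
\end{lemma}

\begin{proof}
Distinct points satisfy $\prod_vd_v(x,x')=e^{-(h(x)+h(x'))/2}$. The points in question are thus separated by at least $e^{-a}/\prod_pr_p$ in an arc of radius $r_\infty$.
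\end{proof}

We often combine this with the following fact, which is seen by factoring into linear forms. If $f$ is a binary form of degree $d$ over $\QQ_v$ with norm $\asymp1$, then
\begin{equation}\label{eq:cover}
\{x:\|f(x)\|_v\le r\}\text{ is covered by $d$ balls of radius }O(r^{1/d}).
\end{equation}
The constant is $1$ when $v$ is finite and $f$ is primitive.

Now let $L$ be a large parameter, fix $S$ and $\delta>0$, and let $n\ge1$ be prime to $S$. Suppose that $\log n\le a=O(L)$.

\begin{definition}
A class $P\in\PP(W)(\ZZ/n)$ is \emph{degenerate at height $a$} if there are a divisor $n'$ of $n$ and a rational point $w\equiv P\pmod{n'}$ such that
\begin{equation}\label{eq:deg}
h(w)+a\le2\log n'+\delta L.
\end{equation}
\end{definition}

We identify $\PP(W)(\QQ_S)$ with $\PP^1(\QQ_S)$ by any local isometries.

\begin{lemma}\label{lem:lattice}
Let $F$ range over a bounded equicontinuous family of functions on $\PP^1(\QQ_S)\times\RR$ supported in a fixed compact set. If $P$ is not degenerate at height $a$, then uniformly as $L\to\infty$,
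\[
\sum_{x\equiv P\ (n)}F(x,h(x)-a)=\frac{e^a}{\psi(n)}\int F\,d\tau_{\PP^1}\,e^u\frac{du}{2}+o\Big(\frac{e^a}{n}\Big).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gap} we may approximate $F$ uniformly. We may thus assume it is uniformly Lipschitz in the real variables and of fixed level at the primes of $S$. Scale $W$ to have covolume one.

The vectors whose reduction lies on $P$ form a sublattice $\Gamma$ of index $n$. Write a shortest vector of $\Gamma$ as $dw$ with $w$ primitive in $W$, and let $\lambda$ be its length. Then $w\equiv P$ modulo $n'=n/\gcd(n,d)$, and $d\ge n/n'$. Since \eqref{eq:deg} fails, the number $A=e^{a/2}/\lambda$ satisfies
\[
A\le e^{a-\delta L/2}/n.
\]

Detect primitivity outside $S$ by M\"obius inversion over squarefree integers $d_1d_2$, where $d_1\mid n$ and $\gcd(d_2,n)=1$. The lattice $\Gamma\cap d_1d_2W$ has covolume $nd_1d_2^2$ and first minimum at least $d_2\lambda$. The weighted sum over its nonzero vectors therefore differs from the corresponding integral by $O(\min(A/d_2,A^2/d_2^2))$. The total error is $O(2^{\omega(n)}A\log(2+A))=o(e^a/n)$. The integrals add up to the stated main term because
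\[
\frac1n\prod_{p\mid n}(1-p^{-1})\prod_{p\nmid n,\ p\notin S}(1-p^{-2})=\frac1{\psi(n)}\prod_{p\notin S}(1-p^{-2}).\qedhere
\]
\end{proof}

\subsection{Roots of quadratic and cubic congruences}\label{sec:roots}

Let $\Delta_1$ be a smooth geometrically irreducible curve in a $\PP^1$-bundle over $\PP^1$. Assume that $\Delta_1\to\PP^1$ is finite of degree at most three and that its discriminant has degree at most four. Choose a model with the same properties outside a finite set $S_0$.

For $t\in\PP^1(\QQ)$ and $n$ prime to $S_0$, let $\varrho_t(n)$ be the number of points of $\Delta_1(\ZZ/n)$ above $t$. Set $\varrho_t(n)=0$ for other $n$. By \eqref{eq:cover} we have $\varrho_t(p^m)\le3p^{m-\lceil m/3\rceil}$. Hence $\sum_m\varrho_t(p^m)p^{-m}=1+O(1/p)$, and
\begin{equation}\label{eq:crude}
\sum_{n\le R}\varrho_t(n)\ll R^{1+\eps}\qquad\text{uniformly in $t$.}
\end{equation}

We call $t$ \emph{inert} if the fiber of $\Delta_1$ above $t$ is the spectrum of a field $K_t$. The other points form a thin set, and $O(Q^{1/2})$ of them have $h(t)\le\log Q$ \cite[\S9.7]{SerMW}.

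We need one deep input. For fields $K$ of degree at most three and $\operatorname{Re}s=\frac12$,
\[
\zeta_K(s)\ll|s|^{O(1)}|d_K|^{1/4-1/2000}.
\]
This follows from \cite{Bur} for abelian fields and from \cite{BHM} for the other cubic fields. By the Phragm\'en--Lindel\"of principle, there is an absolute constant $0<\vartheta<\frac18$ such that $\zeta_K(s)\ll|s|^{O(1)}|d_K|^{1/8-\vartheta}$ for $\operatorname{Re}s=\frac34$.

\begin{lemma}\label{lem:roots}
Let $Q,R\ge1$.
\begin{enumerate}
\item Fix $\Psi\in C_c^\infty(\RR_{>0})$ and $i\in\{0,2\}$. If $t$ is inert, $h(t)\le\log Q$ and $\ell\ge1$, then
\[
\frac1R\sum_{\gcd(n,\ell)=1}\Big(\frac n{\psi(n)}\Big)^i\varrho_t(n)\Psi(n/R)=\kappa+O\big(\ell^\eps(Q/R)^{1/4}Q^{-\vartheta}\big),
\]
where $\kappa$ does not depend on $R$.
\item The sum of $\varrho_t(n)$ over $n\le R$ and inert $t$ with $h(t)\le\log Q$ is $O(QR)$.
\end{enumerate}
\end{lemma}

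\begin{proof}
The discriminant of the fiber above $t$ is a nonzero integer of size $O(Q^2)$, so $d_{K_t}\ll Q^2$. At a prime outside $S_0$ not dividing this integer, $\varrho_t(p^m)$ is the number of primes of degree one in $K_t$ above $p$. The Dirichlet series for the sum in (1) is therefore $\zeta_{K_t}(s)G(s)$, where $G$ is holomorphic and $O((\ell Q)^\eps)$ for $\operatorname{Re}s\ge\frac34$. Here the bound $\varrho_t(p^m)\le3p^{2m/3}$ shows that each exceptional Euler factor is $O(1)$. Mellin inversion and a shift to $\operatorname{Re}s=\frac34$ prove (1).

For (2), suppose first that $R\ll Q$. Fix $n$ and a point of $\Delta_1(\ZZ/n)$, and count $t$ by Lemma~\ref{lem:gap}. This gives
\[
O\Big(Q\sum_{n\le R}\#\Delta_1(\ZZ/n)/n\Big)=O(QR),
\]
since $\#\Delta_1(\ZZ/p^m)=p^m(1+O(p^{-1/2}))$. If $R\ge Q$, then (1) shows that the normalized smooth sum at $R$ differs from the one at $Q$ by $O(1)$. Summing over $t$ and over dyadic ranges finishes the proof.
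\end{proof}

\section{Towers of projective lines}

In this section $X$ satisfies the hypotheses of Theorem~\ref{thm:conic}.

\subsection{Dense towers}

Let $\pi\colon X\to Y$ be one of the given conic bundles. The divisor $\pi^{-1}(\Delta_j)$ has two components. Contracting either one for each $j$ gives a projective bundle over $Y$, and the different choices are related by elementary transformations.

\begin{definition}
A \emph{tower} is a sequence
\[
X\longrightarrow X_3\longrightarrow X_2=Y\longrightarrow X_1=\PP^1\longrightarrow X_0=\operatorname{Spec}\QQ
\]
where $X\to X_3$ is one of these contractions and $X_2\to X_1$ is a ruling which contracts no $\Delta_j$. We write $\pi^{-1}(\Delta_j)=E_j+E_j'$, where $E_j$ is contracted to the curve $C_j\subset X_3$.
\end{definition}

There are finitely many towers. In each of them $\Delta_2,\ldots,\Delta_k$ are sections of the ruling and $\Delta_1$ is as in \S\ref{sec:roots}. This is clear in case (b), and in case (a) when $d_1d_2=0$. Otherwise $\Delta$ is smooth and ample, hence irreducible. It then has degree $d_2\le3$, say, and its discriminant has degree $2d_1(d_2-1)\le4$.

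For $\beta\in N_X$ set
\[
a_i=\pair{\beta}{-K_{X_i/X_{i-1}}},\qquad b_j=\pair{\beta}{E_j},\qquad b=b_1+\cdots+b_k,
\]
so that $\pair{\beta}{-K_X}=a_1+a_2+a_3-b$. The tower is \emph{dense at $\beta$} if $a_1\ge0$, all $b_j\ge0$, and $a_2,a_3\ge b$.

\begin{lemma}\label{lem:dense}
Every $\beta\in\Lambda$ has a dense tower.
\end{lemma}

\begin{proof}
By hypothesis, some $\pi$ has $\pair{\beta}{-K_{X/Y}}\ge0$. This says $a_3\ge b$ for every choice of contraction. Choose $E_j$ so that $\pair{\beta}{E_j}\le\pair{\beta}{E_j'}$. Then $b\le\frac12\pair{\beta}{\Delta}$.

In case (b), let $D$ be the class of a line. Then $-K_{X_2/X_1}=D+\sigma$, and $2D+\sigma-\Delta$ is effective, so $a_2\ge b$.

In case (a), write $\Delta=d_1D_1+d_2D_2$ in terms of the classes of the two rulings. If $d_1d_2=0$, number them so that $d_1=0$. Otherwise number them so that $\pair{\beta}{D_1}\le\pair{\beta}{D_2}$. The ruling with $-K_{X_2/X_1}=2D_2$ then has $a_2\ge b$.

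The remaining inequalities hold because the classes concerned are effective.
\end{proof}

Choose $S_0$ so that all towers spread out, with the properties above, outside $S_0$. Given a tower, equip its rank two bundles with continuous Euclidean norms at $\infty$ and locally constant lattice norms at the primes. We take the norms outside $S_0$ from the models. The fiber of $X_i\to X_{i-1}$ over a rational point is then the projective line of a Euclidean lattice, and $h$ is the height for $-K_{X_i/X_{i-1}}$.

Let $s_j$ be the canonical section of $\mathcal O(E_j)$. Choose a metric with $\|s_j\|_v\le1$ which is the model metric outside $S_0$. For $S\supset S_0$ and $x\notin\bigcup E_j$ set
\[
n_j(x)=\prod_{p\notin S}\|s_j(x)\|_p^{-1},\qquad M_j(x)=\prod_{v\in S}\|s_j(x)\|_v^{-1},
\]
and let $n(x)$ and $M(x)$ be the products over $j$. The integers $n_j(x)$ are pairwise coprime. An integer $n$ prime to $S$ divides $n_j(x)$ exactly when $x$ reduces into $C_j$ modulo $n$. Finally, $\pair{\hh(x)}{E_j}=\log(n_j(x)M_j(x))$.

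\subsection{Upper bounds}\label{sec:upper}

A rational point of $X$, $X_3$ or $X_2$ is \emph{regular} for the tower if its image in $X_2$ is not on $\Delta$ and its image in $X_1$ is inert. A point of $X_1$ is regular if it is inert.

\begin{proposition}\label{prop:upper}
Assume the tower is dense at $\beta\in N_X$. Let $q\ge1$ be prime to $S$ and let $M\ge1$. The number of regular $x\in X(\QQ)$ with
\[
\hh(x)=\beta+O(1),\qquad q\mid n(x),\qquad M(x)\ge M
\]
is $O_S\big((qM)^{-1/4}e^{\pair{\beta}{-K_X}}\big)$. The number of all $x\notin\pi^{-1}(\Delta)$ with $\hh(x)=\beta+O(1)$ is $O\big(e^{(1+\eps)\pair{\beta}{-K_X}}\big)$.
\end{proposition}

\begin{proof}
Let $S'$ consist of $S$ and the primes dividing $q$. Fix the numbers $m_{j,v}=\|s_j(x)\|_v^{-1}$, up to a factor of two for $v\in S$ and exactly for $v\mid q$. Let $m$ be their product. Fix also the parts $n_j$ of $n_j(x)$ prime to $S'$. These satisfy $n_j\asymp e^{b_j}/\prod_vm_{j,v}$.

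Let $y\in X_2$ and $t\in X_1$ be the images of $x$. The ideal of $C_j$ is locally generated by an equation $f_j$ for $\Delta_j$ and a primitive linear form on the fibers. The $E_j$ are disjoint, so $\prod_j\|s_j\|_v\asymp\min_j\|s_j\|_v$, with equality outside $S_0$. For given $y$, the point $x$ therefore lies in one adelic ball of radius $O(e^{-b})$. By Lemma~\ref{lem:gap} there are $O(e^{a_3-b})$ choices for it.

Next, $\|f_j(y)\|_v\ll\|s_j(x)\|_v$ at every place, with constant $1$ outside $S_0$. Apply \eqref{eq:cover} at the places of $S'$ and subdivide the resulting balls. For given $t$, the point $y$ then lies in one of $O_S(3^{\omega(q)}m^{2/3}\varrho_t(n_1))$ adelic balls of radius $O_S(e^{-b})$. Each of them contains $O_S(e^{a_2-b})$ choices for $y$.

By Lemma~\ref{lem:roots}(2), the sum of $\varrho_t(n_1)$ over inert $t$ and over $n_1,\ldots,n_k$ is $O_S(e^{a_1+b}/m)$. The given values $m_{j,v}$ thus contribute
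\[
O_S\big(3^{\omega(q)}m^{-1/3}e^{a_1+a_2+a_3-b}\big).
\]
Summing the geometric series in the $m_{j,v}$ proves the first bound. For the second, use \eqref{eq:crude} in place of Lemma~\ref{lem:roots}, and note that $b\le\pair{\beta}{-K_X}$.
\end{proof}

Let $U\subset X$ be the complement of the divisors $\pi^{-1}(\Delta)$, for all the given conic bundles, and of finitely many effective divisors generating the effective cone. The heights for these divisors are bounded below on $U(\QQ)$, so $\hh(U(\QQ))$ lies within a bounded distance of $\Lambda$.

Let $Z_0$ be the set of rational points which lie outside $U$ or fail to be regular for some tower. It is thin, because each map $X\to X_1$ has geometrically integral generic fiber. Lemma~\ref{lem:dense} and Proposition~\ref{prop:upper} give the following.

\begin{corollary}\label{cor:upper}
Uniformly in $\beta\in N_X$, there are $O(e^{\pair{\beta}{-K_X}})$ points $x\notin Z_0$ with $\hh(x)=\beta+O(1)$. There are $O(B^{1+\eps})$ points of $U(\QQ)$ with $H(x)\le B$.
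\end{corollary}

\subsection{Ascending the tower}\label{sec:ascend}

Call $\beta_0\in\Lambda$ \emph{generic} if $\pair{\beta_0}{-K_X}=1$ and $\beta_0$ vanishes on no nonzero element of $\Pic X$. Fix such a point and a tower which is dense at it. Let
\[
\beta=L\beta_0,\qquad L\to\infty.
\]
Then $a_1$, $b_j$, $a_2-b$ and $a_3-b$ are positive multiples of $L$. So is $\pair{\beta}{D}$ for any nonzero effective divisor $D$. From now on, constants may depend on $\beta_0$.

Let $\mathcal T_i$ be the set of triples $(z,\nn,P)$ where
\begin{itemize}
\item[--] $z\in X_i(\QQ)$ is regular,
\item[--] $\nn=(n_1,\ldots,n_k)$ is a list of pairwise coprime positive integers prime to $S$, with product $n$,
\item[--] and $P=(P_j)$, where $P_j\in C_j(\ZZ/n_j)$ maps to the reduction of $z$.
\end{itemize}
For such $\nn$ put $g(\nn)=n^2\psi(n)^{-3}\prod_j\#C_j(\ZZ/n_j)$, and put $g(\nn)=0$ for other lists.

The function $g$ is multiplicative. For $p\notin S$ it equals $1+O(p^{-1/2})$ on a power of $p$ in a single coordinate. Hence $g=1*\gamma$ with $\sum|\gamma(\nn)|/n<\infty$. It follows that $g$ has a mean value $c_S$ over boxes whose sides tend to infinity, and that
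\begin{equation}\label{eq:cS}
c_S=\prod_{p\in S}(1-p^{-1})^k\prod_{p\notin S}\big(1+O(p^{-3/2})\big).
\end{equation}

\begin{proposition}\label{prop:ascend}
Let $i\in\{1,2,3\}$ and $\Phi\in C_c(X_i(\QQ_S)\times N_{X_i}\times\RR^k)$. Set $A_i=a_1+\cdots+a_i+(2-i)b$. Then
\begin{multline*}
e^{-A_i}\sum_{(z,\nn,P)\in\mathcal T_i}\Big(\frac n{\psi(n)}\Big)^{3-i}\Phi\big(z,\hh(z)-\beta|_{\Pic X_i},(\log n_j-b_j)_j\big)\\
\longrightarrow c_S\int\Phi\,d\mm_{X_i}\,e^{(2-i)(\xi_1+\cdots+\xi_k)}\,d\xi.
\end{multline*}
\end{proposition}

\begin{proof}
We only consider triples whose heights and moduli are in the ranges allowed by the support of $\Phi$. By Lemmas~\ref{lem:roots}(2) and~\ref{lem:gap} there are $O(e^{A_i})$ of these in $\mathcal T_i$. The constant $\delta$ in \eqref{eq:deg} will be taken small in terms of $\beta_0$.

\smallskip
\emph{The first floor.}
We may assume that $\Phi$ is the product of a function on $X_1(\QQ_S)\times N_{X_1}$ and smooth functions of the $\xi_j$. For $j\ge2$, the point $P_j$ is determined by $t=z$, and $\#C_j(\ZZ/n_j)=\psi(n_j)$.

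Suppose $b_1>(1-2\vartheta)a_1$. Apply Lemma~\ref{lem:roots}(1) to the sum over $n_1$. It shows that replacing $b_1$ by $(1-2\vartheta)a_1$ changes the normalized sum by $O(e^{\eps L-\vartheta a_1/2})=o(1)$. The rest of this step uses only that $a_1$ and the $b_j$ are positive multiples of $L$. We may therefore assume $b_1\le(1-2\vartheta)a_1$. We may also include the points $t$ which are not inert, since by \eqref{eq:crude} they contribute $O(e^{a_1/2+b+\eps L})=o(e^{A_1})$.

We claim that only $o(e^{2b_1})$ pairs $(n_1,P_1)$ give a class in $\PP^1(\ZZ/n_1)$ which is degenerate at height $a_1$. Consider $n'\asymp R'$ in \eqref{eq:deg}. There are $O(R'^2e^{\delta L-a_1})$ choices for $w$. By \eqref{eq:crude} there are then $O(R'^{1+\eps})$ choices for $n'$ and $P_1\bmod n'$, and each extends in $O((e^{b_1}/R')^{2+\eps})$ ways. Summing over dyadic $R'\ll e^{b_1}$ gives $O(e^{3b_1-a_1+(\delta+\eps)L})$, which proves the claim.

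By Lemma~\ref{lem:gap}, each degenerate pair gives $O(e^{a_1-b_1})$ points $t$, so these pairs are negligible. For the other pairs we sum over $t$ by Lemma~\ref{lem:lattice}. The result is
\[
e^{a_1}\sum_{\nn}g(\nn)\int\Phi\big(\cdot,\cdot,(\log n_j-b_j)_j\big)\,d\mm_{X_1}+o(e^{A_1}),
\]
and the case $i=1$ follows from the definition of $c_S$.

\smallskip
\emph{The inductive step.}
Let $i\in\{2,3\}$. By the Chinese remainder theorem, a triple $(z,\nn,P)\in\mathcal T_{i-1}$ determines a class modulo $n$ in the fiber of $X_i$ over $z$. The triples of $\mathcal T_i$ above it are the rational points in this class, apart from at most four points of $\Delta$ when $i=2$. Call the triple degenerate if its class is degenerate at height $a_i$. We will prove that
\begin{equation}\label{eq:rare}
\text{only $o(e^{A_{i-1}})$ triples of $\mathcal T_{i-1}$ are degenerate.}
\end{equation}
Granting this, use Lemma~\ref{lem:gap} for the degenerate triples and Lemma~\ref{lem:lattice} for the others. The factor $1/\psi(n)$ equals $n/\psi(n)$ times $e^{-b-\sum\xi_j}$. Moreover, $\mm_{X_i}$ is obtained by integrating the fiber measures $d\tau_{\PP^1}e^u\,du/2$ against $\mm_{X_{i-1}}$, since $-K_{X_i/X_{i-1}}$ has degree two on the fibers. The assertion for $i$ thus follows from the assertion for $i-1$.

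To prove \eqref{eq:rare} we need the height of a point on a rational section. Write $X_i=\PP(\mathcal W)$, and let $\Sigma\subset X_i$ be a prime divisor of degree one on the fibers. It is cut out by a map $\lambda\colon\mathcal W\to\mathcal A$ to a line bundle, which vanishes at most on a finite set. We have $2\Sigma=-K_{X_i/X_{i-1}}+2\mathcal A-\det\mathcal W$. Suppose $\lambda(z)\ne0$ and let $w=\ker\lambda(z)$. Then $h(w)$ is twice the arithmetic degree of $\mathcal W_z/w$ minus that of $\mathcal W_z$. It follows that
\begin{equation}\label{eq:section}
h(w)+a_i=2\pair{\beta}{\Sigma}+2\sum_v\log\|\lambda(z)\|_v+O(1).
\end{equation}
When $i=2$, the map $\lambda$ vanishes nowhere and the sum over $v$ is $O(1)$.

\smallskip
\emph{Proof of \eqref{eq:rare} for $i=2$.}
Let $w\in X_2(\QQ)$ and $n'$ satisfy \eqref{eq:deg} for the triple $(t,\nn,P)$. Suppose $w\in\Delta_j$. Then $\Delta_j$ is a section, as $t$ is inert. Also $n'\mid n_j$, as the components of $\Delta$ are disjoint. Now \eqref{eq:section} gives
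\[
h(w)+a_2-2\log n'\ge2\pair{\beta}{E_j'}-O(1),
\]
which contradicts \eqref{eq:deg}. If $w\in\sigma$ and $\sigma\not\subset\Delta$, then $n'=1$, and \eqref{eq:section} again gives a contradiction.

For the remaining $w$ the height $h(w)$ is bounded below. For given $t$ and $n'\asymp R'$, Lemma~\ref{lem:gap} therefore leaves $O(R'^2e^{\delta L-a_2})$ choices for $w$. Since $w\notin\Delta$, the modulus $n'$ divides a nonzero integer of size $e^{O(L)}$ determined by $w$. There are thus $e^{o(L)}$ choices for the integers $n_j'=\gcd(n',n_j)$, and $w$ determines $P$ modulo these.

Write $n_j=n_j'l_jl_j'$, where every prime of $l_j$ divides $n_j'$ and $l_j'$ is prime to $n_j'$. There are $e^{o(L)}$ choices for the $l_j$. The point $P$ has at most $l_1\varrho_t(l_1')$ extensions. By \eqref{eq:crude} there are $O(e^{b+\eps L}/R')$ ways to complete the triple. Summing over $t$ and dyadic $R'\ll e^b$ gives
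\[
O\big(e^{A_1-(a_2-b)+(\delta+\eps)L}\big)=o(e^{A_1}).
\]

\smallskip
\emph{Proof of \eqref{eq:rare} for $i=3$.}
By the divisor bound, each $y\in X_2(\QQ)$ occurs in $e^{o(L)}$ triples. It is enough to show that $O(e^{A_2-\eta L})$ points $y$ occur in degenerate triples, for some $\eta>0$. Let $w$ and $n'$ satisfy \eqref{eq:deg}. Since $y\notin\Delta$, we may regard $w$ as a point of $X$.

Suppose first that $w\in U$. As $n'\mid n(w)$ and $n'\ll e^b$, we have
\[
\log H(w)\le A_2+h(w)-\log n'+O(1)\le A_2-(a_3-b)+\delta L+O(1).
\]
The point $w$ determines $y$, so Corollary~\ref{cor:upper} gives the required bound.

Otherwise $w$ lies on a component of $X-U$. If this component does not map birationally to $X_2$, then $y$ lies in a fixed thin set. The four integral Cox coordinates of $y$ on the toric surface $X_2$ lie in a box of volume $O(e^{A_2})$, whose sides are all exponentially large in $L$. Cut this box into cubes. The large sieve for thin sets \cite[Ch.~13]{SerMW} uses only reductions modulo primes, so it saves a power of the side length uniformly in the position of the cube. This again gives the required bound.

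It remains to treat a component whose image $\Sigma\subset X_3$ is a rational section. Let $J$ be the set of $j$ with $C_j\subset\Sigma$. The zero scheme of $\lambda$ and the images of $C_j\cap\Sigma$ for $j\notin J$ are finite subschemes of $X_2$. Choose two nonzero sections $g_1,g_2$ of line bundles on $X_2$ which vanish on all of them. We take $g_1$ to be a binary form pulled back from $X_1$, and $g_2$ to vanish identically on no fiber of the ruling. Give them adelic metrics of norm at most one. We may discard the thin set $g_1=0$. Put
\[
\kappa(y)=-\sum_v\log\max(\|g_1(y)\|_v,\|g_2(y)\|_v).
\]
Then
\[
\sum_v\log\|\lambda(y)\|_v\ge-\kappa(y)-O(1),\qquad
\log n'\le\sum_{j\in J}b_j+k\kappa(y)+O(1).
\]
The class $\Sigma-\sum_{j\in J}E_j$ on $X$ is effective and nonzero. So \eqref{eq:deg} and \eqref{eq:section} force $\kappa(y)\ge cL$ for some $c>0$.

Fix the image $t$ of $y$. The finite places contribute $\log q$ to $\kappa(y)$, where $q$ divides a nonzero integer of size $e^{O(L)}$ determined by $t$. There are $e^{o(L)}$ choices for $q$. For each of them,
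\[
\|g_2(y)\|_p\le|q|_p\ \text{ for all $p$},\qquad \|g_2(y)\|_\infty\le qe^{-cL}.
\]
Let $d\ge1$ bound the degree of $g_2$ on the fibers. By \eqref{eq:cover}, the point $y$ lies in one of $e^{o(L)}$ adelic balls of radius $O(e^{-cL/d})$. By Lemma~\ref{lem:gap}, the total number of such $y$ is $O(e^{a_1+\eps L}(1+e^{a_2-cL/d}))$, as required.
\end{proof}

\subsection{Points of given multi-height}

\begin{proposition}\label{prop:box}
Let $\beta_0$ be generic, let $Z\supset Z_0$ be thin, and let $\Phi\in C_c(X(\Ad)\times N_X)$. Then as $L\to\infty$,
\[
e^{-L}\sum_{x\in X(\QQ)-Z}\Phi(x,\hh(x)-L\beta_0)\longrightarrow\int\Phi\,d\mm_X.
\]
\end{proposition}

\begin{proof}
Keep the notation of \S\ref{sec:ascend}. We first prove the assertion for the sum over all points which are regular for the chosen tower. By Proposition~\ref{prop:upper} we may approximate $\Phi$ uniformly, and so assume that it depends on finitely many places. Let $S\supset S_0$ contain these places.

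Multiply $\Phi$ by a continuous cutoff which is $1$ for $M(x)\le M$ and $0$ for $M(x)\ge2M$, and call the result $\Phi_M$. By Proposition~\ref{prop:upper}, this changes the normalized sum by $O_S(M^{-1/4})$.

Write $N_X=N_{X_3}\times\RR^k$ using the $E_j$. Apply Proposition~\ref{prop:ascend} with $i=3$ to the function
\[
(x,u,\xi)\longmapsto\Phi_M\big(x,u,(\xi_j+\log M_j(x))_j\big).
\]
This is continuous and compactly supported on $X_3(\QQ_S)\times N_{X_3}\times\RR^k$, and $A_3=L$. Since $K_X=K_{X_3}+\sum E_j$, we have
\[
M(x)\prod_{v\in S}d\tau_{X_3,v}=\prod_{v\in S}d\tau_{X,v}.
\]
By \eqref{eq:cS}, the limit in Proposition~\ref{prop:ascend} is therefore
\begin{equation}\label{eq:limit}
\prod_{p\notin S}\big(1+O(p^{-3/2})\big)\int\Phi_M\,d\mm_X.
\end{equation}

A triple of $\mathcal T_3$ is a regular point $x$ together with divisors $n_j\mid n_j(x)$. The triples with $n_j=n_j(x)$ for all $j$ give the sum we want. For the others, let $q_j=n_j(x)/n_j$ and $q=\prod q_j>1$.

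Then $\hh(x)=\beta'+O(1)$, where $\beta'$ is obtained from $\beta$ by adding $\log q_j$ to $b_j$. If $q\le e^{\delta L}$ with $\delta$ small, the tower is still dense at $\beta'$. Proposition~\ref{prop:upper}, applied with the set $S_0$, bounds the number of these triples by $O(q^{-5/4}e^L)$ for each list $(q_j)$. Their normalized contribution is thus
\[
O\Big(\sum_{\substack{q>1\\ q\text{ prime to }S}}q^{-6/5}\Big),
\]
with a constant independent of $S$ and $M$.

If $q>e^{\delta L}$, fix the underlying triple in $\mathcal T_2$. There are $e^{o(L)}$ choices for $(q_j)$, and by Lemma~\ref{lem:gap} there are then $O(1+e^{a_3-b-\delta L})$ choices for $x$. These triples contribute $o(e^L)$.

Now let $L\to\infty$, then $M\to\infty$, and finally let $S$ exhaust all places. In view of \eqref{eq:limit}, this proves the assertion for regular points.

Every point outside $Z$ is regular. The closure of a thin set in $X(\Ad)$ has Tamagawa measure zero (\cite[Theorem~3.6.2]{SerGal}, cf.~\cite[\S3]{BL}). By the equidistribution just proved, the regular points of $Z$ do not affect the limit.
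\end{proof}

\subsection{Proof of the main theorem on conic bundles}

By \S\ref{sec:heights} we may shift $\hh$ so that $\pair{\hh(x)}{-K_X}=\log H(x)$. Let $G\in C_c(\RR)$. Choose a linear projection $\mathrm{pr}$ from $N_X$ onto the hyperplane $\pair{u}{-K_X}=0$, and a continuous compactly supported function $\chi$ of integral one on this hyperplane. Set
\[
\Phi(x,u)=f(x)\,G(\pair{u}{-K_X})\,\chi(\mathrm{pr}\,u).
\]
Then
\[
\sum_{x\notin Z}f(x)G(\log H(x)-L)
=L^{\rho-1}\int_{\pair{\beta_0}{-K_X}=1}\ \sum_{x\notin Z}\Phi(x,\hh(x)-L\beta_0)\,d\beta_0.
\]
By Corollary~\ref{cor:upper} the integrand is $O(e^L)$. It vanishes unless $\beta_0$ is within $O(1/L)$ of the slice of $\Lambda$, which is compact because $-K_X$ is ample. Almost every point of that slice is generic. By Proposition~\ref{prop:box} and dominated convergence, the sum equals
\[
e^LL^{\rho-1}\left(\alpha(X)\int f\,d\tau_X\int G(u)e^u\,du+o(1)\right).
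\]
Take $L=\log B$ and let $G$ approximate the indicator function of $[-A,0]$. By Corollary~\ref{cor:upper}, the points with $H(x)\le e^{-A}B$ contribute $O(e^{-A}B(\log B)^{\rho-1})$. Letting $A\to\infty$ proves Theorem~\ref{thm:conic}.\qed

\section{Fano threefolds of large Picard number}

We now deduce Theorem~\ref{thm:fano}. We use the numbering of \cite{MM}, in which the family added in the erratum is 4-13.

\subsection{Descending the conic bundles}

It is enough to check the hypotheses of Theorem~\ref{thm:conic} over $\overline\QQ$. Indeed, since $X$ is split, every geometric line bundle is defined over $\QQ$. So is every contraction of $X$, being given by a complete linear system, and so is each exceptional divisor. The base $Y$ has a rational point and trivial Galois action on its Picard group, so it is $\PP^1\times\PP^1$ or $\FF_1$ over $\QQ$. The $\PP^1$-bundle over $Y$ carries a line bundle of relative degree one, so it is the projectivization of a vector bundle.

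We will also use the following observation. Suppose $\PP(\mathcal V)$ has disjoint sections $\Sigma$ and $\Sigma'$, and all the blown-up curves lie in $\Sigma$. Then
\begin{equation}\label{eq:two}
-K_{X/Y}=\Big(\Sigma-\sum E_j\Big)+\Sigma'\quad\text{is effective.}
\end{equation}

\subsection{Proof of the main theorem on Fano threefolds}

The families 4-9, 4-10, 4-11, 4-12, 5-2 and 5-3 are toric. For split toric Fano varieties over $\QQ$, the asymptotic formula on the open torus is proved in \cite{BT} and equidistribution in \cite{Hua}. Equidistribution allows any metric and the removal of any thin set, as above. We go through the other families.

\subsubsection{Families 4-8, 4-6, 4-3 and 4-13}
Here $X$ is the blowup of $(\PP^1)^3$ along a curve $C$ of tridegree $(1,1,d)$, with $d=0,1,2,3$ respectively. Forgetting the first or the second factor embeds $C$ as a curve of bidegree $(1,d)$, so both projections are admissible. Let $D_i$ be the hyperplane classes and $E$ the exceptional divisor. The two relative anticanonical classes are $2D_1-E$ and $2D_2-E$. Their sum is effective because $C$ lies on a surface of class $D_1+D_2$.

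\subsubsection{Family 4-1}
Here $X$ is a divisor of multidegree $(1,1,1,1)$ in $(\PP^1)^4$. The projection to any three factors is the blowup of a smooth intersection $C$ of two divisors of tridegree $(1,1,1)$. A fiber of a further projection to two factors meets $C$ in length at most one, since $-K_X$ is ample. So $C$ embeds as a curve of bidegree $(2,2)$, and every projection to two factors is admissible. Two complementary projections have relative anticanonical classes $\pm(D_1+D_2-D_3-D_4)$, with sum zero.

\subsubsection{Family 4-2}
Here $X$ is the blowup of the cone over a smooth quadric surface, at its vertex and along an elliptic curve on the quadric. Blowing up the vertex gives $\PP(\mathcal O\oplus\mathcal O(1,1))$ over $\PP^1\times\PP^1$. The curve has bidegree $(2,2)$ in a section disjoint from the exceptional one, so \eqref{eq:two} applies.

\subsubsection{Family 4-5}
Here $X$ is the blowup of $\PP^1\times\PP^2$ along $\PP^1\times\{p\}$ and along a curve of bidegree $(2,1)$ lying over a line $\ell\not\ni p$. The first blowup is $\PP^1\times\FF_1$. This is a projective bundle over $\PP^1\times\PP^1$ with disjoint sections $\PP^1\times\ell$ and $\PP^1\times\sigma$. The second curve lies in the first section and has $d_1+d_2=3$, so \eqref{eq:two} applies.

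\subsubsection{Family 4-7}
Let $W\subset\PP^2\times\PP^2$ be the flag threefold, with hyperplane classes $D_1$ and $D_2$. Here $X$ is the blowup of disjoint fibers of the two projections, with exceptional divisors $G_1$ and $G_2$. Blowing up the first fiber gives a projective bundle over $\FF_1$. The second fiber maps isomorphically onto a line disjoint from $\sigma$. We obtain an admissible conic bundle with relative anticanonical class $2D_2-D_1-G_2$. Adding the class obtained by symmetry gives $(D_1-G_1)+(D_2-G_2)$, which is effective.

\subsubsection{Families 4-4 and 5-1}
Let $C$ be a smooth conic on a smooth quadric threefold $Q$. Blow up $C$, and then the exceptional lines over two points $p_1,p_2$ (family 4-4) or three points $p_1,p_2,p_3$ (family 5-1) of $C$. Let $G_i$ be the divisor over $p_i$.

The first threefold is also obtained by blowing up $p_1$ and $p_2$, and then the strict transform of $C$. Write $Q$ as $uv=q(y_0,y_1,y_2)$, with $p_1$ and $p_2$ the points where $y=0$. Their blowup is a conic bundle over $\PP^2$. It is the blowup of $\PP(\mathcal O\oplus\mathcal O(1))$ along the conic $q=0$ in a section, and its relative anticanonical class is $G_1+G_2$. The curve $C$ is a smooth fiber, so blowing it up is a base change to $\FF_1$. Thus family 4-4 has an admissible conic bundle with effective relative anticanonical class $G_1+G_2$.

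The line over $p_3$ maps isomorphically onto $\sigma$. Family 5-1 therefore has an admissible conic bundle with $\Delta=\Delta_1+\sigma$ and relative anticanonical class $G_1+G_2-G_3$. Permuting the points gives three such classes, with sum $G_1+G_2+G_3$.

\subsubsection{Families 6-1 and 7-1}
Here $X=\PP^1\times S$ for a del Pezzo surface $S$ of degree five or four. A pencil of conics $|F|$ on $S$ has three or four singular fibers respectively. It gives an admissible conic bundle on $X$, with $\Delta$ of bidegree $(0,3)$ or $(0,4)$ and relative anticanonical class $-K_S-2F$. In degree five there are five pencils, whose classes add up to $-2K_S$, so the relative classes add up to $-K_S$. In degree four there are two pencils with $F+F'=-K_S$, and the relative classes add up to zero.

These are all the families with $4\le\rho\le7$, so Theorem~\ref{thm:fano} follows from Theorem~\ref{thm:conic}.\qed

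\end{document}
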